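\documentclass[10pt,reqno]{amsart}
\usepackage{amssymb,amsmath}
\usepackage[hidelinks]{hyperref}
\newcommand{\Acirc}{\mathring{A}}
\newcommand{\Sc}{\operatorname{Sc}}
\newcommand{\Rc}{\operatorname{Rc}}
\newcommand{\dv}{\operatorname{div}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\RR}{\mathbb{R}}
\allowdisplaybreaks
\newtheorem{prop}{Proposition}[section]
\newtheorem{thm}[prop]{Theorem}
\newtheorem{lem}[prop]{Lemma}
\newtheorem{coro}[prop]{Corollary}
\newtheorem*{rema}{Remark}

\title[Global maximizers of the Hawking mass]{Global maximizers of the Hawking mass and uniqueness of surfaces of Willmore type in asymptotically Schwarzschild manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study large closed surfaces in an asymptotically Schwarzschild three-manifold. Koerber showed that the spheres of Willmore type found by Lamm, Metzger and Schulze maximize the Hawking mass among nearly centred spheres of the same area. Under the growth condition on the scalar curvature used by Eichmair and Koerber, we prove that they are the unique maximizers among all closed surfaces of the same area outside a fixed compact set. They are also the only large surfaces of Willmore type with non-negative Hawking mass there. This settles two conjectures of Eichmair, Koerber, Metzger and Schulze. If the scalar curvature is non-negative, the maximizing property extends to all surfaces which enclose an arbitrarily small fixed neighbourhood of the horizon.
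\end{abstract}
\maketitle

\section{Introduction}

Let $(M,g)$ be a complete, connected Riemannian three-manifold, possibly with compact boundary. The Hawking mass of a closed surface $\Sigma\subset M$ is
$$
m_H(\Sigma):=\frac{R}{2}\bigg(1-\frac1{16\pi}\int_\Sigma H^2d\mu\bigg),
$$
where the area radius $R$ is defined by $|\Sigma|=4\pi R^2$. In an asymptotically flat exterior region with non-negative scalar curvature, the Hawking mass of a connected outward minimizing surface is at most the ADM mass (see \cite{HI}). On the other hand, small wrinkles make it arbitrarily negative. It is therefore natural to ask which surfaces of a given area have the largest Hawking mass.

We consider this question in \textit{asymptotically Schwarzschild} manifolds of mass $m>0$. This means that, in a chart covering the complement of a compact set,
$$
g=\phi^4g_e+h,\qquad \phi=1+\frac m{2r},\qquad |\partial^jh|\leq \eta\, r^{-2-j}\quad\text{for } 0\leq j\leq4 .
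$$
Here $g_e$ is the Euclidean metric, $r=|x|$, and $\eta$ is any constant. We write $B_s$ for the open region inside the coordinate sphere of radius $s$, and $r_{\min}$ for the minimum of $r$ on a surface. Unless we say otherwise, surfaces are smooth, closed and embedded. They may be disconnected and of any genus. A surface $\Sigma$ \textit{encloses} a set if that set meets neither $\Sigma$ nor the unbounded component of $M\setminus\Sigma$.

The corresponding isoperimetric problem is well understood. The end is foliated by stable constant mean curvature spheres (see \cite{HY}), and the leaves are the unique large isoperimetric surfaces (see \cite{Bray,EM}). In the classification of large stable constant mean curvature spheres, a main difficulty was to exclude \textit{slowly divergent} sequences, that is, sequences with $r_{\min}\to\infty$ and $r_{\min}/R\to0$ (see \cite{QT,CE}).

The area-constrained critical points of the Hawking mass are called \textit{surfaces of Willmore type}. They satisfy
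\begin{align}
\Delta H+H(\Rc(\nu,\nu)+|\Acirc|^2+\lambda)=0\label{EL}
\end{align}
for some $\lambda\in\RR$. Lamm, Metzger and Schulze \cite{LMS} foliated the end by such spheres when $\eta$ is small and the scalar curvature satisfies $|\Sc|\leq\eta r^{-5}$. In the same setting, Koerber \cite{K} used the area preserving Willmore flow to show that each leaf maximizes the Hawking mass among spheres of the same area whose barycentre is small compared to $R$. Eichmair and Koerber \cite{EK1,EK2} later constructed the spheres for arbitrary $\eta$, using the conditions
\begin{align}
\Sc&\geq-o(r^{-4}),\label{lower}\\
r\,\partial_r(r^2\Sc)&\leq o(r^{-2}).\label{growth}
\end{align}
Condition (\ref{growth}) implies (\ref{lower}), and it holds if $\Sc=o(r^{-4})$. Under (\ref{growth}), their construction gives one sphere for each large area, and we label the spheres accordingly.

\begin{thm}[{\cite[Theorem 6 and Remark 7]{EK2}}]\label{EK}
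Let $(M,g)$ be asymptotically Schwarzschild and satisfy (\ref{growth}). There are $\epsilon_0>0$ and, for each large $R$, a sphere of Willmore type $\Sigma(R)$ of area $4\pi R^2$ with the following property. Given $\delta>0$, every sphere of Willmore type with sufficiently large area radius $R$, with $\delta R<r_{\min}<\delta^{-1}R$ and with $\int|\Acirc|^2d\mu<\epsilon_0$ equals $\Sigma(R)$. If $\partial_r(r^2\Sc)\leq0$ outside a compact set, the upper bound on $r_{\min}$ is not needed.\footnote{This last statement is recorded under our decay assumption in \cite{EK2} and in \cite[Theorem 1]{EKMS}. It goes back to \cite[Theorem 11]{EK1}, where five derivatives of $h$ are assumed to decay. We use it only for the last sentence of Theorem \ref{main3}.}
\end{thm}

Eichmair, Koerber, Metzger and Schulze \cite{EKMS} then showed that, under (\ref{lower}), there is no slowly divergent sequence of spheres of Willmore type with $m_H\geq0$ and $\log R=o(r_{\min})$. For manifolds with $\partial_r(r^2\Sc)\leq0$, they made two conjectures. The first is that the logarithmic condition is superfluous. The second is that $\Sigma(R)$ maximizes the Hawking mass among all spheres of the same area with $r_{\min}$ sufficiently large. They noted that both were open even in the Schwarzschild manifold. We prove both, starting with the second.

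\begin{thm}\label{main1}
Let $(M,g)$ be asymptotically Schwarzschild and satisfy (\ref{lower}). There are $r_0,R_0$ such that, for every $R\geq R_0$, the Hawking mass attains its maximum among all surfaces in $M\setminus B_{r_0}$ of area $4\pi R^2$. Every maximizer is a sphere of Willmore type enclosing $B_{r_0}$. If (\ref{growth}) holds, then every surface $\Sigma\subset M\setminus B_{r_0}$ of area $4\pi R^2$ satisfies
$$
m_H(\Sigma)\leq m_H(\Sigma(R)),
$$
with equality if and only if $\Sigma=\Sigma(R)$.
\end{thm}

Compared with \cite[Theorem 1.2]{K}, there is no centring, topological or smallness assumption. Like \cite{EK1,EK2,EKMS}, we require decay of four derivatives of $h$ rather than three. Uniqueness can fail if (\ref{growth}) is replaced by $\Sc\geq0$.

If the scalar curvature is non-negative everywhere, the competitors may also enter the compact part of $M$. We say that $(M,g)$ has \textit{horizon boundary} if $\partial M$ is empty or minimal and every closed immersed minimal surface lies in $\partial M$.

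\begin{thm}\label{main2}
Let $(M,g)$ be asymptotically Schwarzschild with horizon boundary and $\Sc\geq0$. Let $U$ be a bounded open neighbourhood of $\partial M$. If $R$ is sufficiently large, the maximizers of Theorem \ref{main1} are exactly the maximizers of the Hawking mass among all surfaces in $M\setminus U$ which enclose $\partial M$ and have area $4\pi R^2$. In particular, if $\partial M=\emptyset$ and (\ref{growth}) holds, then $\Sigma(R)$ is the unique maximizer among all surfaces of its area in $M$.
\end{thm}

Some neighbourhood of the horizon has to be removed even in the Schwarzschild manifold, see the remark at the end of section 6. The next result contains the first conjecture.

\begin{thm}\label{main3}
Let $(M,g)$ be asymptotically Schwarzschild with
\begin{align}
\liminf_{r\to\infty}r^4\Sc>-2m^2.\label{sharp}
\end{align}
There are $r_0,\delta>0$ such that every surface of Willmore type $\Sigma\subset M\setminus B_{r_0}$ with $m_H(\Sigma)\geq0$ satisfies $r_{\min}\geq\delta R$. If moreover (\ref{growth}) holds, $R$ is sufficiently large and $\Sigma$ encloses $B_{r_0}$, then $\Sigma=\Sigma(R)$. If $\partial_r(r^2\Sc)\leq0$ outside a compact set, it is not necessary to assume that $\Sigma$ encloses $B_{r_0}$.
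\end{thm}

The constant $2m^2$ in (\ref{sharp}) is optimal. We also obtain the bound $m_H\leq m$ for arbitrary surfaces far out (Corollary \ref{masscor}) and a convergence result for the area preserving Willmore flow without a centring assumption (Corollary \ref{flow}).

The main step towards Theorems \ref{main1} and \ref{main2} is to show that a large surface with Hawking mass close to $m$ encloses a large ball. If it does not, its exterior contains a definite amount of Ricci curvature. As in the rigidity argument of Schoen and Yau \cite{SY}, we use this curvature to lower the mass. We impose a Neumann condition on the conformal factor, so that $\int H^2d\mu$ does not change. An inequality of Bray and Miao \cite{BM} then gives a contradiction. The use of inverse mean curvature flow, on which that inequality rests, to locate large surfaces has a precedent in \cite{CE}.

For Theorem \ref{main3}, we follow \cite{EKMS} in dividing $H$ by the static potential and in testing (\ref{EL}) with a translation. In \cite{EKMS}, the quotient is compared with $2/R$, which requires the logarithmic condition. We compare it instead with its own value at the point closest to the origin. We never determine this value. Every error term is proportional to it, so it cancels.

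The paper is structured as follows. Section 2 contains notation, an area bound and the results that we quote. In section 3, we describe large surfaces with non-negative Hawking mass and prove a Sobolev inequality on their exterior. In section 4, we carry out the deformation of the metric, and in section 5 we prove Theorem \ref{main3}. Theorems \ref{main1} and \ref{main2} and their corollaries are proved in section 6. The appendix contains the two examples concerning sharpness.

\section{Preliminaries}

We write $\nu$, $A$, $\Acirc$, $H$ and $d\mu$ for the outward normal, the second fundamental form, its traceless part, the mean curvature and the area element of a surface. The ambient connection is $\overline\nabla$. Euclidean quantities carry the subscript $e$, a dot denotes the Euclidean inner product, and $B_t(y)$ is a Euclidean ball. The letter $c$ denotes positive constants which depend only on $(M,g)$ and $U$. The numbering of quoted results refers to the arXiv versions where these exist.

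Let $L(h):=\dv_e\dv_eh-\Delta_e\tr_eh$, and let $f:=(2-\phi)/\phi$ be the static potential of the Schwarzschild metric. The decay of $h$ gives
\begin{gather}
\Rc=mr^{-3}(g_e-3\,dr\otimes dr)+O(r^{-4}),\qquad \Sc=L(h)+O(r^{-5}),\label{curv}\\
\overline\nabla^2f=f\Rc+O(r^{-4}),\qquad \overline\Delta f=O(r^{-4}).\label{static}
\end{gather}
On any surface in the end (see \cite[section 1]{LMS}),
\begin{equation}\label{compare}
\begin{gathered}
\nu=\phi^{-2}\nu_e+O(r^{-2}),\qquad d\mu=(\phi^4+O(r^{-2}))d\mu_e,\\
|A_e|\leq c(|A|+r^{-2}),\qquad|\Acirc_e|\leq c(|\Acirc|+r^{-2}|A|+r^{-3}).
\end{gathered}
\end{equation}

We treat two settings at once. In both, $g$ is a metric on $\RR^3$ and the surfaces lie in a closed set $N$. Fix a large radius $r_*$.
\begin{itemize}
\item[(E)] We extend $g$ from the end to $\RR^3$ in any way and put $N=\{r\geq r_*\}$.
\item[(G)] The assumptions of Theorem \ref{main2} hold and $N=M\setminus U$. By \cite[Lemma 4.1]{HI}, $M$ is diffeomorphic to $\RR^3$ with finitely many balls removed. Smooth spheres in $\RR^3$ bound balls and diffeomorphisms of $S^2$ extend to the ball, so we may assume that this identification agrees with the chart near infinity. We extend $g$ over the removed balls.
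\end{itemize}

In setting (G), no non-zero stationary $2$-varifold has compact support in $N$. This follows from the work of White (see \cite[section 2]{W2} and \cite[Theorem 11.1]{W1}). Indeed, the level set flow of a large coordinate ball always contains $\partial M$ and the support of such a varifold. It decreases to a compact set bounded by smooth closed minimal surfaces. The unbounded component of the complement of this set lies in $M$ and has its boundary in $\partial M$. It therefore equals $M\setminus\partial M$.

The balls $B_{(1+|y|)/2}(y)$ have uniformly bounded geometry after scaling to unit size. Hence Simon's monotonicity inequality \cite{Si} gives, for any closed immersed surface and $0<s\leq t\leq(1+|y|)/2$,
\begin{align}
s^{-2}|\Sigma\cap B_s(y)|\leq c\,t^{-2}|\Sigma\cap B_t(y)|+c\int_{\Sigma\cap B_t(y)}H^2d\mu.\label{mono}
\end{align}
Letting $s\to0$, we obtain
\begin{align}
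1\leq c\,t^{-2}|\Sigma\cap B_t(y)|+c\int_{\Sigma\cap B_t(y)}H^2d\mu\qquad\text{if }y\in\Sigma.\label{density}
\end{align}

\begin{lem}\label{area}
Every closed immersed surface $\Sigma$ in $N$ satisfies
$$|\Sigma\cap B_t(y)|\leq c\,t^2\int_\Sigma H^2d\mu$$
for all $y\in\RR^3$ and $t>0$. In particular, $\int_\Sigma H^2d\mu\geq c^{-1}$.
\end{lem}
\begin{proof}
Let $\chi(r)$ be non-decreasing, with $\chi=0$ for $r\leq r_*/2$ and $\chi=1$ for $r\geq r_*$. For $t\geq r_*$, put $X=\chi\max\{r,t\}^{-2}r\overline\nabla r$. Since $\overline\nabla^2r^2=2g+O(r^{-1})$, we have
$$
\dv_\Sigma X\geq\chi t^{-2}\quad\text{in }B_t,\qquad \dv_\Sigma X\geq2r^{-2}\nu(r)^2-cr^{-3}\quad\text{outside }B_t.
$$
The identity $\int\dv_\Sigma X\,d\mu=\int Hg(X,\nu)d\mu$ and Young's inequality give
$$
t^{-2}\int_{\Sigma\cap B_t}\chi\,d\mu\leq c\int_\Sigma H^2d\mu+c\int_{\Sigma\setminus B_t}r^{-3}d\mu,
$$
with $c$ independent of $r_*$. Let $\Theta<\infty$ be the supremum of the left hand side over $t\geq r_*$. By dyadic decomposition, the last term is at most $c\Theta/r_*$. Since $r_*$ is large, $\Theta\leq c\int H^2d\mu$.

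In setting (G) we also have
$$
|\Sigma\cap B_{r_*}|\leq c\int_{\Sigma\cap B_{2r_*}}|H|d\mu+c\,|\Sigma\cap B_{2r_*}\setminus B_{r_*}|.
$$
Otherwise, a sequence of counterexamples, restricted to $B_{2r_*}$ and divided by their areas, would subconverge to a non-zero stationary varifold supported in $N\cap\overline B_{r_*}$. Young's inequality now gives $|\Sigma\cap B_{r_*}|\leq c\int H^2d\mu$.

This proves the estimate for $t\geq(1+|y|)/2$, because then $B_t(y)\subset B_{3t}$. The remaining case follows from (\ref{mono}). For the last claim, take $y\in\Sigma$ and let $t\to0$.
\end{proof}

Note that $m_H(\Sigma)\geq0$ means $\int H^2d\mu\leq16\pi$. For such surfaces, Lemma \ref{area} and dyadic decomposition give, for $p\geq 0$ and $r_*\leq s\leq t\leq\infty$,
\begin{align}
\int_{\Sigma\cap\{s\leq r\leq t\}}r^{-p}d\mu\leq c(p)\int_s^{2t}\tau^{1-p}d\tau.\label{powers}
\end{align}

\begin{lem}\label{param}
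Let $\Sigma$ be an immersed sphere with $m_H(\Sigma)\geq0$ and $r_{\min}$ sufficiently large. Then $\Sigma$ is embedded and $\int|\Acirc|^2d\mu\leq c\,r_{\min}^{-1}$. Let $4\pi R_e^2=|\Sigma|_e$. There are $a\in\RR^3$ and a parametrization $\psi:S^2\to R_e^{-1}(\Sigma-a)$ with $\psi^*g_e=\omega^2g_{S^2}$ such that
\begin{gather}
\|\psi-\operatorname{id}\|_{W^{2,2}}+\|\omega-1\|_{L^\infty}\leq c\,r_{\min}^{-1/2},\label{dlm}\\
\tfrac12|y-z|\leq|\psi(y)-\psi(z)|\leq2|y-z|\qquad\text{for all }y,z\in S^2.\label{chord}
\end{gather}
\end{lem}
\begin{proof}
The Gauss equation, the Gauss--Bonnet theorem and (\ref{powers}) give
$$
2\int_\Sigma|\Acirc|^2d\mu=\int_\Sigma H^2d\mu-16\pi+\int_\Sigma(2\Sc-4\Rc(\nu,\nu))d\mu\leq c\,r_{\min}^{-1}.
$$
By (\ref{compare}), the same bound holds for $\int|\Acirc_e|^2d\mu_e$. Hence $\int H_e^2d\mu_e<32\pi$, and $\Sigma$ is embedded by \cite{LY}. The theorem of De Lellis and M\"uller \cite{DM1,DM2} provides $\psi$ and bounds the left hand side of (\ref{dlm}) by $c\|\Acirc_e\|_{L^2}$. The upper bound in (\ref{chord}) follows from the bound on $\omega$.

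For the lower bound, suppose first that $t=|y-z|$ is less than a small absolute constant. Use normal coordinates on the disc $D$ of radius $2t$ about $y$, and let $T$ be the mean of $d\psi$ over $D$. Then
$$t^{-1/2}\|d\psi-T\|_{L^4(D)}\leq c\|\partial^2\psi\|_{L^2(D)}\leq c(t+r_{\min}^{-1/2}).$$
Since $d\psi$ is almost an isometry at every point, so is $T$. Morrey's inequality applied to $\psi-T$ gives the lower bound. For larger $t$, it follows because $\psi$ is uniformly close to the identity.
\end{proof}

We also need the following two results.

\begin{lem}[{\cite[Lemma 8 and Proposition 10]{EKMS}}]\label{ekms}
Consider a sequence of spheres of Willmore type with $m_H\geq0$, $r_{\min}\to\infty$ and $r_{\min}=O(R)$. Put $\epsilon=R^{-1/2}+r_{\min}^{-1}$. Then
$$
\int_\Sigma\big|A-R^{-1}g|_\Sigma\big|^2d\mu=O(\epsilon^2),\qquad A-R^{-1}g|_\Sigma=O(\epsilon\, r^{-1}).
$$
\end{lem}

\begin{thm}[{\cite[Corollary 1]{BM}}]\label{bm}
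Let $E\subset\RR^3$ be the exterior of a connected surface $\Sigma$. Let $\hat g$ be a metric on $\overline E$ with non-negative scalar curvature, ADM mass $\hat m$ and $\partial^j(\hat g-g_e)=O(r^{-1-j})$ for $j\leq2$. If $\int_\Sigma\hat H^2d\hat\mu\leq16\pi$, then
$$
\hat m\geq\bigg(1-\Big(\frac1{16\pi}\int_\Sigma\hat H^2d\hat\mu\Big)^{1/2}\bigg)\operatorname{cap}(\Sigma,\hat g).
$$
Here $\operatorname{cap}(\Sigma,\hat g)$ is the infimum of $\frac1{4\pi}\int_E|du|_{\hat g}^2dv_{\hat g}$ over locally Lipschitz functions with $u=0$ on $\Sigma$ and $u\to1$ at infinity.
\end{thm}

\section{Large surfaces with non-negative Hawking mass}

The surfaces in this section satisfy no equation and no genus bound, and in setting (G) they may enter the compact part of $M$. We therefore argue by varifold compactness. Related quantitative results in Euclidean space can be found in \cite{LS,BZ}.

Let $\Sigma_i\subset N$ satisfy $m_H(\Sigma_i)\geq0$, and let $y_i\in\RR^3$ and $t_i>0$ satisfy $|y_i|+t_i\to\infty$. Put $\hat\Sigma_i=t_i^{-1}(\Sigma_i-y_i)$. The correspondingly rescaled metrics are uniformly equivalent to $g_e$. Along a subsequence, they converge to $g_e$ locally in $C^4$ away from at most one point $o=\lim(-y_i/t_i)$.

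By Lemma \ref{area} and Allard's compactness theorem \cite{Al}, a subsequence of $\hat\Sigma_i$ converges to an integral varifold $V$ with $\|V\|(B_t(y))\leq ct^2$. Away from $o$, it has square integrable mean curvature, and $\int H^2d\mu$ is lower semicontinuous on open sets. Cutting off a test vector field in $B_t(o)$ changes the first variation by $O(t)$, so the point $o$ is removable. We call $V$ a \textit{limit at $(y_i,t_i)$}. Finally, (\ref{density}) shows the following:
\begin{equation}\label{support}
\parbox{0.85\textwidth}{if $z\neq o$ is a limit of points of $\hat\Sigma_i$ and the measures $H^2d\mu$ do not concentrate at $z$, then $z\in\operatorname{spt}V$.}
\end{equation}

\begin{lem}\label{round}
Let $\Sigma_i\subset N$ satisfy $m_H(\Sigma_i)\geq0$ and $R_i+r_{\min}(\Sigma_i)\to\infty$. Then $\Sigma_i$ is connected for large $i$. There are $a_i\in\RR^3$ such that $R_i^{-1}(\Sigma_i-a_i)$ converges to the unit sphere, both in Hausdorff distance and as a varifold with multiplicity one. The measures $H^2d\mu$ converge to four times the area measure of the unit sphere.
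\end{lem}
\begin{proof}
It suffices to prove this along a subsequence. Suppose first that the $\Sigma_i$ are connected. Fix a large integer $n$. By Lemma \ref{area}, there is $\tau>0$ such that $\Sigma_i$ contains $n$ points at distance at least $2\tau R_i$ from each other and from the origin. For one of them, say $y_i$, the integral of $H^2$ over $\Sigma_i\cap B_{\tau R_i}(y_i)$ is at most $16\pi/n$. By (\ref{density}), a limit $V$ at $(y_i,R_i)$ is non-zero. It has finite mass, and hence compact support by monotonicity.

A non-zero compactly supported integral $2$-varifold has $\int H^2\geq16\pi$, with equality only for a round sphere of multiplicity one (see \cite[Proposition 2.1]{LS}). So $V$ is such a sphere and no energy is lost in the limit. In particular, the measures $H^2d\mu$ converge to that of $V$. By (\ref{support}) and connectedness, $\hat\Sigma_i$ converges to this sphere in Hausdorff distance. Its area is therefore $4\pi$.

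In general, Lemma \ref{area} shows that each component carries energy at least $c^{-1}$, so the number of components is bounded. The argument above applies to a component of largest area, whose energy thus tends to $16\pi$. Hence there is no other component for large $i$.
\end{proof}

We say that $\Sigma$ is \textit{$\beta$-flat at $(y,t)$} if there is a plane $\Pi$ through $y$ such that $\Sigma\cap B_t(y)$ lies within distance $\beta t$ of $\Pi$, and $\Pi\cap B_t(y)$ lies within distance $\beta t$ of $\Sigma$.

\begin{lem}\label{flat}
Given $\beta>0$, there are $r_1,R_1,\delta>0$ with the following property. If $\Sigma\subset N$ satisfies $m_H(\Sigma)\geq0$ and $R\geq R_1$, then $\Sigma$ is $\beta$-flat at $(y,t)$ whenever $y\in\Sigma$, $0<t\leq\delta R$ and $|y|+t\geq r_1$.
\end{lem}
\begin{proof}
Otherwise there are counterexamples with $R_i\to\infty$, $t_i=o(R_i)$ and $|y_i|+t_i\to\infty$. By Allard's regularity theorem \cite{Al}, there is $\theta>1$ such that a stationary integral $2$-varifold in $\RR^3$ with density at infinity at most $\theta$ is zero or a plane of multiplicity one.

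Let $s_i$ be the largest $s\in[t_i,R_i]$ with $|\Sigma_i\cap\overline B_s(y_i)|\geq\theta\pi s^2$, and put $s_i=t_i$ if there is none. A ball of radius $s\leq1$ centred on the unit sphere cuts out area $\pi s^2$. Hence Lemma \ref{round} gives $s_i=o(R_i)$. By the same lemma, the energy in $B_{ns_i}(y_i)$ tends to zero for each $n$. A limit $V$ at $(y_i,s_i)$ is therefore stationary, and $\|V\|(B_s(0))\leq\theta\pi s^2$ for $s>1$. So $V$ is zero or a plane of multiplicity one. In particular, $|\Sigma_i\cap\overline B_{s_i}(y_i)|<\theta\pi s_i^2$ for large $i$, which forces $s_i=t_i$.

The rescaled surfaces are connected, contain the origin and have diameters tending to infinity. Their local Hausdorff limit thus contains the origin and has no isolated point. By (\ref{support}), it agrees with $\operatorname{spt}V$ away from $o$. It is therefore a plane through the origin, a contradiction.
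\end{proof}

\begin{coro}\label{sphere}
If $m_H(\Sigma)\geq0$ and both $r_{\min}$ and $R$ are sufficiently large, then $\Sigma$ is a sphere.
\end{coro}
\begin{proof}
Apply Lemma \ref{flat} with the constant $\beta$ from Reifenberg's topological disc theorem \cite{Re}. For all $y\in\Sigma$ and $t\leq c^{-1}R$, the set $\Sigma\cap B_t(y)$ then lies in a topological disc contained in $\Sigma\cap B_{ct}(y)$. Hence the surfaces $R^{-1}\Sigma$, with the Euclidean distance, have a common local contractibility function. Compact metric spaces of bounded dimension with a common local contractibility function are homotopy equivalent once their Gromov--Hausdorff distance is small (see \cite{P}). The claim follows from Lemma \ref{round}.
\end{proof}

The next proof uses the chaining argument familiar from the theory of John domains.

\begin{lem}\label{exterior}
There is $r_1$ such that the following holds for every $\Sigma\subset N$ with $m_H(\Sigma)\geq0$ and $R$ sufficiently large. Let $E$ be the unbounded component of $\RR^3\setminus\Sigma$.
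\begin{itemize}
\item[(i)] $E$ is disjoint from a ball $B_{(1-o(1))R}(a)$, where $o(1)\to0$ as $R\to\infty$.
\item[(ii)] If $s\geq r_1$ and $\Sigma$ does not enclose $\overline B_{2s}$, then $E\cap\{2s<r<4s\}$ contains a ball of radius $s/10$.
\item[(iii)] $\|v\|_{L^6(E\setminus B_{r_1})}\leq c\|\partial v\|_{L^2(E)}$ for all $v\in C_c^1(\overline E)$.
\end{itemize}
\end{lem}
\begin{proof}
Take $r_1$ and $\delta$ from Lemma \ref{flat} with $\beta=1/100$. Let $d$ be the Euclidean distance to $\Sigma$. We claim that if $0<d(z)\leq\delta R/3$ and $|z|+2d(z)\geq r_1$, then there is $z'$ with
\begin{align}
|z'-z|=\tfrac12d(z),\qquad d(z')\geq\tfrac54d(z).\label{step}
\end{align}
Let $y\in\Sigma$ be closest to $z$ and write $d=d(z)$. Then $\Sigma$ is $\beta$-flat at $(y,3d)$, and $z$ has distance at least $(1-3\beta)d$ from the corresponding plane. Move $z$ away from this plane by $d/2$. The new point has distance at least $(3/2-6\beta)d$ from $\Sigma\cap B_{3d}(y)$ and at least $3d/2$ from the rest of $\Sigma$. This proves the claim.

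The points $z$ and $z'$ lie in the same component of $\RR^3\setminus\Sigma$, and $|z'|+2d(z')\geq|z|+2d(z)$. The step can therefore be repeated until $d>\delta R/3$.

By Lemma \ref{round}, $\Sigma$ is connected and has Hausdorff distance $o(R)$ from a sphere $\partial B_R(a)$. Starting from a point $z$ of the bounded component with $|z|\geq r_1$, we reach a point of that component with $d>\delta R/3$. It must lie in $B_R(a)$, and (i) follows. Consequently, every $z\in E$ with $d(z)>\delta R/3$ lies outside $B_R(a)$. For such a point, (\ref{step}) is achieved by moving radially away from $a$.

Thus every $z_0\in E\setminus B_{r_1}$ starts an infinite sequence $z_k\in E$ satisfying (\ref{step}). With $d_k=d(z_k)$, we have $\frac54d_k\leq d_{k+1}\leq\frac32d_k$ and $|z_k-z_0|\leq2d_k$.

For (ii), the connected set $E$ contains a point $z_0$ with $|z_0|=3s$. Take $B_{s/10}(z_k)$ for the first $k$ with $d_k\geq s/10$.

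For (iii), put $D_k=B_{d_k}(z_k)\subset E$. Consecutive balls overlap in a fixed fraction of their volume, and the mean of $v$ over $D_k$ tends to zero. The Poincar\'e inequality and \cite[Lemma 7.16]{GT} give
$$
|v(z_0)|\leq c\int_{D_0}\frac{|\partial v|}{|x-z_0|^2}dx+c\sum_{k\geq0}d_k^{-2}\int_{D_k}|\partial v|dx\leq c\int_E\frac{|\partial v|}{|x-z_0|^2}dx.
$$
In the last step, we used that $|x-z_0|\leq3d_k$ on $D_k$ and that $d_k$ grows geometrically. The Hardy--Littlewood--Sobolev inequality now gives (iii).
\end{proof}

\section{A barrier for the Hawking mass}

In this section, we show that a large surface which fails to enclose a given ball loses a definite amount of Hawking mass.

\begin{prop}\label{barrier}
Assume (\ref{lower}). There are $\gamma,s_0>0$ such that for every $s\geq s_0$ there is $R_2(s)$ with the following property. Let $\Sigma\subset N$ satisfy
$$R\geq R_2(s),\qquad m_H(\Sigma)>m-\gamma/s.$$
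In setting (E), suppose that $r_{\min}\geq s$. In setting (G), suppose that $\Sigma$ encloses $\partial M$. Then $\Sigma$ is a sphere which encloses $\overline B_{2s}$.
\end{prop}
\begin{proof}
We may assume that $\gamma/s_0<m$, so that the results of section 3 apply. By Corollary \ref{sphere}, it suffices to show that $\Sigma$ encloses $\overline B_{2s}$. Suppose that it does not, and let $E$ be its exterior. All constants $c$ below are independent of $s$ and $\Sigma$.

\textit{Step 1: the background metric.} We choose a metric $g_0$ on $\RR^3$ which equals $g$ near $\Sigma$ and on $\{r\geq s/2\}$, and a smooth function $P$ supported in $\{r\geq s/8\}$, such that
$$
c^{-1}g_e\leq g_0\leq c\,g_e,\qquad\Sc_{g_0}+P\geq0\ \text{ on }E,\qquad0\leq P\leq\epsilon_sr^{-4}.
$$
Here $\epsilon_s\to0$ as $s\to\infty$. In setting (G) we have $E\subset M$, and we take $g_0=g$ and $P=0$.

In setting (E), let $\Phi$ be a smooth radial function with $\Phi=1/r$ for $r\geq1/2$ and $\Delta_e\Phi<0$ for $r<1/2$. Let $\zeta$ be a cut-off function with $\zeta=0$ on $[0,1/8]$ and $\zeta=1$ on $[1/4,\infty)$. Put
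$$
\phi_0=1+\frac m{2s}\Phi(x/s),\qquad g_0=\phi_0^4g_e+\zeta(r/s)h.
$$
In $B_{s/2}$, we have $\Sc_{g_0}=-8\phi_0^{-5}\Delta_e\phi_0+L(\zeta h)+O(s^{-5})$. In $B_{s/4}$, this is at least $c^{-1}s^{-3}-cs^{-4}>0$. Outside $B_{s/4}$, (\ref{curv}) and (\ref{lower}) give $\Sc_{g_0}\geq\Sc-cr^{-5}\geq-\epsilon_sr^{-4}$. We take $P=\epsilon_s\zeta(r/s)r^{-4}$.

\textit{Step 2: a local perturbation.} Let $D\subset E$ be the ball from Lemma \ref{exterior} (ii). Let $\chi\geq0$ be a fixed non-zero bump function, translated and scaled so as to have compact support in $D$. For a small $\tau>0$, put
$$
g_1=g_0+\tau s^{-1}\chi\,dr\otimes dr,\qquad Q=\Sc_{g_1}-\Sc_{g_0}-P.
$$
The linearization of the scalar curvature in a direction $k$ is $-\langle k,\Rc\rangle$ plus a divergence. By (\ref{curv}), $-\langle dr\otimes dr,\Rc\rangle\geq c^{-1}s^{-3}$ on $D$. On $D$, the difference $\Sc_{g_1}-\Sc_{g_0}$ is $O(\tau s^{-3})$ and agrees with its linearization up to $O(\tau^2s^{-4})$. Therefore
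\begin{gather}
\int_EQ\,dv_{g_1}\geq(c^{-1}\tau-c\tau^2-c\epsilon_s)s^{-1},\label{gain}\\
\|Q\|_{L^{6/5}}\leq c(\tau+\epsilon_s)s^{-1/2},\qquad\|Q\|_{L^{3/2}}\leq cs^{-1}.\label{small}
\end{gather}

\textit{Step 3: a conformal change.} For large $s$, the support of $Q$ is disjoint from $B_{r_1}$. By (\ref{small}) and Lemma \ref{exterior} (iii), the form $\int_E(8|dv|_{g_1}^2+Qv^2)dv_{g_1}$ is coercive on the completion of $C_c^1(\overline E)$ in the Dirichlet norm. Hence there is a solution $w=1+v$, smooth up to $\Sigma$, of
$$
8\Delta_{g_1}w=Qw\ \text{ in }E,\qquad\nu(w)=0\ \text{ on }\Sigma,
$$
and it satisfies
\begin{align}
\|\partial v\|_{L^2(E)}\leq c\|Q\|_{L^{6/5}},\qquad\bigg|\int_EQv\,dv_{g_1}\bigg|\leq c\|Q\|^2_{L^{6/5}}.\label{vest}
\end{align}
Near infinity, $Q$ is a constant multiple of $r^{-4}$. The usual asymptotic analysis (see \cite{SY,Ba}) gives $w=1+\kappa r^{-1}+o(r^{-1})$, with corresponding estimates for two derivatives. Testing the equation with $\min\{w,0\}$ shows that $w\geq0$. By the strong maximum principle and the Hopf lemma, $w>0$ on $\overline E$.

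The metric $\hat g=w^4g_1$ has scalar curvature $w^{-4}(\Sc_{g_0}+P)\geq0$. By the divergence theorem, its mass is
$$\hat m=m+2\kappa=m-\frac1{16\pi}\int_EQw\,dv_{g_1}.$$
We fix $\tau$ small and then take $s_0$ large. By (\ref{gain})--(\ref{vest}), there is $\gamma>0$, independent of $s$ and $\Sigma$, such that
\begin{align}
\hat m\leq m-2\gamma/s.\label{drop}
\end{align}
Since $g_1=g$ near $\Sigma$ and $\nu(w)=0$, we have $\hat H^2d\hat\mu=H^2d\mu$.

\textit{Step 4: the capacity.} We now keep $s$ fixed and let $R$ be large. Let $a$ be as in Lemma \ref{exterior} (i) and $Y=|x-a|^{-3}(x-a)$. Let $u$ be a test function for the capacity. By truncation, we may assume that $0\leq u\leq1$. Since $\dv_eY=0$, $\|Y\|_{L^2(E)}=O(R^{-1/2})$ and $\|\partial v\|_{L^2(E)}\leq c$, we have
$$
\int_Ew\,du(Y)\,dx=4\pi-\int_Eu\,dv(Y)\,dx=4\pi+O(R^{-1/2}).
$$
The Cauchy--Schwarz inequality gives
\begin{align*}
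(4\pi-o(1))^2&\leq\int_Ew^2|du|^2_{g_1}dv_{g_1}\int_E\Big(1+\frac c{1+r}\Big)|x-a|^{-4}dx\\
&\leq\frac{4\pi+o(1)}R\int_E|du|^2_{\hat g}dv_{\hat g}.
\end{align*}
Hence $\operatorname{cap}(\Sigma,\hat g)\geq(1-o(1))R$. Write $\int_\Sigma H^2d\mu=16\pi\sigma^2$ with $0\leq\sigma\leq1$. Theorem \ref{bm} and (\ref{drop}) give
$$
m_H(\Sigma)=\frac R2(1-\sigma^2)\leq R(1-\sigma)\leq(1+o(1))(m-2\gamma/s).
$$
For large $R$, this contradicts the assumption on $m_H(\Sigma)$.
\end{proof}

\section{Slowly divergent surfaces of Willmore type}

In this section, we prove Theorem \ref{main3}. We begin with a linear estimate on the unit sphere.

\begin{lem}\label{holder}
There are $\alpha\in(0,1)$ and $c>0$ with the following property. Let $d$ be the distance to a point $y_0\in S^2$. Let $\mathbf a$ be a measurable symmetric endomorphism field on $S^2$ with eigenvalues in $[1/2,2]$. If $u\in W^{1,2}(S^2)$ solves $\dv(\mathbf a\nabla u)=G$ with $|G|\leq d^{\alpha-2}$, then $|u-u(y_0)|\leq c\,d^\alpha$.
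\end{lem}
\begin{proof}
Let $D_t=\{d<t\}$ for $t\leq1$. By the De Giorgi--Nash theorem, there is $\theta\in(0,1)$ such that the oscillation on $D_{t/4}$ of a solution of the homogeneous equation is at most $\theta$ times its oscillation on $D_t$. Choose $\alpha\in(0,1)$ with $4^{-\alpha}>\theta$, and choose $1<q<2/(2-\alpha)$.

The solution on $D_t$ with right hand side $G$ and zero boundary values is bounded by $ct^{2-2/q}\|G\|_{L^q(D_t)}\leq ct^\alpha$ (see \cite[Theorem 8.16]{GT}). Hence
$$\operatorname{osc}_{D_{t/4}}u\leq\theta\operatorname{osc}_{D_t}u+ct^\alpha.$$
The energy estimate and local boundedness give $\operatorname{osc}_{S^2}u\leq c\|G\|_{L^q}\leq c$. The claim follows by iteration.
\end{proof}

Now consider a slowly divergent sequence of surfaces of Willmore type with $m_H\geq0$. By Corollary \ref{sphere}, they are eventually spheres. We omit the index, allow constants to depend on the sequence, and write $\rho=r_{\min}$ and $\epsilon=R^{-1/2}+\rho^{-1}$. Slow divergence implies
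\begin{align}
\epsilon^2=o(\rho^{-1}).\label{eps}
\end{align}
Lemma \ref{param} and Lemma \ref{ekms} give
\begin{align}
r\leq cR,\qquad|\Acirc|\leq c\epsilon r^{-1},\qquad|A|\leq c(R^{-1}+\epsilon r^{-1})\leq cr^{-1}\label{pointwise}
\end{align}
on $\Sigma$. Choose $p\in\Sigma$ with $|p|=\rho$, and put $u=H/f$ and $u_0=u(p)$.

\begin{lem}\label{harnack}
Far enough along the sequence, we have $u_0\neq0$ and
$$
|u-u_0|\leq c\epsilon^2|u_0|(r/\rho)^\alpha,\qquad|\lambda|\leq c\epsilon^2|u_0|R^{-1}(R/\rho)^\alpha.
$$
\end{lem}
\begin{proof}
By (\ref{static}), $\Delta f=-f\Rc(\nu,\nu)-H\nu(f)+O(r^{-4})$ on $\Sigma$. Together with (\ref{EL}), this gives
\begin{align}
\dv(f^2\nabla u)=f\Delta H-H\Delta f=-f^2(\lambda+q)u,\label{ueq}
\end{align}
where $q=|\Acirc|^2-f^{-1}H\nu(f)+O(r^{-4})$. Since $R^{-1}\leq\epsilon^2$ and $r^{-1}\leq\epsilon$, (\ref{pointwise}) shows that $|q|\leq c\epsilon^2r^{-2}$.

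Let $\Lambda=\max_\Sigma|u|(\rho/r)^\alpha$. By Lemma \ref{ekms}, $\int f^2u\,d\mu=\int fH\,d\mu=(8\pi+o(1))R$. In particular, $\Lambda>0$. Integrating (\ref{ueq}) and using (\ref{powers}), we find
\begin{align}
|\lambda|\leq cR^{-1}\epsilon^2\Lambda\int_\Sigma r^{-2}(r/\rho)^\alpha d\mu\leq c\epsilon^2\Lambda R^{-1}(R/\rho)^\alpha.\label{lam}
\end{align}
As $|u|\leq cr^{-1}$ and $r\leq cR$, it follows that $|\lambda u|\leq c\epsilon^2\Lambda\rho^{-\alpha}r^{\alpha-2}$. The same bound holds for $|qu|$. Therefore
$$
|\dv(f^2\nabla u)|\leq c\epsilon^2\Lambda\rho^{-\alpha}r^{\alpha-2}.
$$

We pull this back to $S^2$ by the parametrization of Lemma \ref{param}. By (\ref{dlm}), the coefficients tend uniformly to the identity. Let $d$ be the distance on $S^2$ to the preimage of $p$. Since $|x-p|\leq2|x|$ on $\Sigma$, (\ref{chord}) gives $r\geq c^{-1}Rd$. The pulled back right hand side is thus bounded by $c\epsilon^2\Lambda(R/\rho)^\alpha d^{\alpha-2}$. By Lemma \ref{holder},
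$$
|u-u_0|\leq c\epsilon^2\Lambda(Rd/\rho)^\alpha\leq c\epsilon^2\Lambda(r/\rho)^\alpha.
$$
This implies $\Lambda\leq|u_0|+c\epsilon^2\Lambda$, and so $\Lambda\leq2|u_0|$ eventually. Inserting this in the last estimate and in (\ref{lam}) completes the proof.
\end{proof}

\begin{lem}\label{flux}
Uniformly in the unit vector $b\in\RR^3$,
$$
\int_\Sigma(\Sc+2m^2r^{-4})\,b\cdot\nu_e\,d\mu_e=o(\rho^{-2}).
$$
\end{lem}
\begin{proof}
Translating $\Sigma$ in the direction $b$ amounts to keeping $\Sigma$ fixed and varying the metric in the direction
$$
\partial_bg=2\varphi g+k,\qquad\text{where }\varphi=2\partial_b\log\phi,\quad k=\partial_bh-2\varphi h.
$$
Note that $|\partial_bg|\leq cr^{-2}$, $|d\varphi|+|k|\leq cr^{-3}$ and $|\overline\nabla k|\leq cr^{-4}$. The variation of $H^2d\mu$ in the direction $2\varphi g$ is $4H\nu(\varphi)d\mu$. In the direction $k$, it is $H(J+O(|A||k|))d\mu$, where
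$$
J=\nu(\tr k)-(\dv k)(\nu)-\dv_\Sigma\big(k(\nu,\cdot)^T\big)=O(r^{-4}).
$$
By (\ref{EL}), the variation of $\int H^2d\mu$ is $2\lambda$ times the variation of the area. Hence
\begin{align}
\bigg|\int_\Sigma H(4\nu(\varphi)+J)d\mu\bigg|\leq c|\lambda|\int_\Sigma r^{-2}d\mu+c\int_\Sigma|H||A|r^{-3}d\mu.\label{balance}
\end{align}
From Lemma \ref{harnack}, (\ref{pointwise}) and (\ref{powers}), we obtain
\begin{align*}
|\lambda|\int_\Sigma r^{-2}d\mu&\leq c\epsilon^2|u_0|R^{-1}(R/\rho)^\alpha\log(R/\rho)\leq c\epsilon^2|u_0|\rho^{-1},\\
\int_\Sigma|H||A|r^{-3}d\mu&\leq c|u_0|(R^{-1}\rho^{-1}+\epsilon\rho^{-2}),\\
\int_\Sigma|H-u_0f|r^{-3}d\mu&\leq c\epsilon^2|u_0|\rho^{-1}.
\end{align*}
By (\ref{eps}), all three are $o(|u_0|\rho^{-2})$. We may therefore replace $H$ by $u_0f$ on the left of (\ref{balance}) and divide by $u_0$. This gives
$$
\int_\Sigma f(4\nu(\varphi)+J)d\mu=o(\rho^{-2}).
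$$

Replacing $fJ$ by $J$ costs $O(\rho^{-3})$, and the tangential divergence in $J$ then integrates to zero. Using (\ref{compare}) and $f\phi^2=1+O(r^{-2})$, we arrive at
$$
\int_\Sigma\partial_bZ\cdot\nu_e\,d\mu_e=o(\rho^{-2}),\qquad Z:=8\nabla_e\log\phi+\nabla_e\tr_eh-\dv_eh.
$$
Since $\partial_bZ-(\dv_eZ)b=\operatorname{curl}(Z\times b)$, this integral equals $\int_\Sigma(\dv_eZ)\,b\cdot\nu_e\,d\mu_e$. Finally, $\phi$ is harmonic, so (\ref{curv}) gives
$$
\dv_eZ=-8|\nabla_e\log\phi|^2-L(h)=-2m^2r^{-4}-\Sc+O(r^{-5}).
$$
The error term contributes $O(\rho^{-3})$, and the claim follows.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main3}]
If the first assertion fails, there is a sequence as above. We apply Lemma \ref{flux} with $b=\nu_e(p)$. By (\ref{sharp}), we have $c^{-1}r^{-4}\leq\Sc+2m^2r^{-4}\leq cr^{-4}$ on $\Sigma$.

Fix $n\geq2$. By (\ref{chord}), every point of $\Sigma\cap B_{n\rho}$ is joined to $p$ by a curve in $\Sigma$ of length at most $cn\rho$. By (\ref{compare}) and (\ref{pointwise}), $|A_e|=o(\rho^{-1})$. Hence eventually $b\cdot\nu_e\geq1/2$ on $\Sigma\cap B_{n\rho}$. Moreover, $|\Sigma\cap B_{2\rho}|\geq c^{-1}\rho^2$ by Lemma \ref{param}. Using (\ref{powers}) outside $B_{n\rho}$, we see that the integral in Lemma \ref{flux} is at least $(c^{-1}-cn^{-2})\rho^{-2}$. For large $n$, this is a contradiction.

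For the remaining assertions, let $R$ be large. Then $r_{\min}\geq\delta R$ is large too. So $\Sigma$ is a sphere by Corollary \ref{sphere}, and $\int|\Acirc|^2d\mu<\epsilon_0$ by Lemma \ref{param}. If $\Sigma$ encloses $B_{r_0}$, then $r_{\min}\leq2R$ by Lemma \ref{round}. Theorem \ref{EK} now applies in both cases.
\end{proof}

\section{Maximizers of the Hawking mass}

\begin{proof}[Proof of Theorem \ref{main1}]
We work in setting (E). Fix $r_0=s\geq s_0$ so large that Lemma \ref{param} and Theorem \ref{main3} apply outside $B_s$. Let $\mu(R)\leq R/2$ be the supremum of the Hawking mass over the surfaces in $\{r\geq s\}$ of area $4\pi R^2$. The coordinate sphere of this area has Hawking mass $m+O(R^{-1})$, so
\begin{align}
\mu(R)\geq m-cR^{-1}.\label{sup}
\end{align}
Let $R$ be large. By Proposition \ref{barrier}, every maximizer is a sphere enclosing $\overline B_{2s}$. It does not touch $\partial B_s$ and is therefore of Willmore type. If (\ref{growth}) holds, it equals $\Sigma(R)$ by Theorem \ref{main3}. It remains to show that a maximizer exists.

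By a weak immersion we mean a map in $W^{2,2}\cap W^{1,\infty}(S^2,\RR^3)$ whose pull-back metric is uniformly positive definite. By Proposition \ref{barrier}, there is a maximizing sequence of spheres enclosing $\overline B_{2s}$. By Lemma \ref{param}, their conformal parametrizations are bounded in $W^{2,2}\cap W^{1,\infty}$, with conformal factors bounded from below. A subsequence converges weakly in $W^{2,2}$, uniformly, and with first derivatives converging almost everywhere. The limit is a weak immersion $\Psi$ of area $4\pi R^2$ with image in $\{r\geq2s\}$.

In coordinates, the product of $H$ and the square root of the area density is affine in the second derivatives. Its coefficients converge boundedly almost everywhere, so the product converges weakly in $L^2$. Hence $m_H(\Psi)\geq\mu(R)$.

Conversely, let $\tilde\Psi$ be any weak immersion into $\{r>s\}$ of area $4\pi R^2$, and mollify it. Since $d\tilde\Psi\in W^{1,2}$, the Poincar\'e inequality shows that the derivative of the mollified map is everywhere close to a nearby value of $d\tilde\Psi$. The mollified maps are therefore uniformly non-degenerate immersions, and they converge in $W^{2,2}$ with bounded derivatives. After dilations by factors tending to one, they have area $4\pi R^2$, and their Hawking masses tend to $m_H(\tilde\Psi)$. Those with non-negative Hawking mass are embedded by Lemma \ref{param}. Thus $m_H(\tilde\Psi)\leq\mu(R)$.

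So $\Psi$ minimizes $\int H^2d\mu$ among weak immersions into $\{r>s\}$ of the same area. The constraint is non-degenerate, because dilations change the area to first order. By the regularity theory of Mondino and Rivi\`ere \cite{MR}, a weak immersion which is an area-constrained critical point of the Willmore energy is a smooth immersion in a conformal parametrization. By Lemma \ref{param}, it is an embedding. Its image is a maximizer.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main2}]
By Theorem \ref{main3}, the maximizers of Theorem \ref{main1} enclose $B_{\delta R}$. For large $R$, they therefore lie in $M\setminus U$ and enclose $\partial M$. Let $\Sigma\subset M\setminus U$ enclose $\partial M$, have area $4\pi R^2$ and satisfy $m_H(\Sigma)\geq\mu(R)$. Apply Proposition \ref{barrier} in setting (G) with a fixed $s\geq\max\{s_0,r_0\}$. By (\ref{sup}), $\Sigma$ lies in $M\setminus B_{r_0}$ if $R$ is large. Hence it is one of the maximizers of Theorem \ref{main1}.
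\end{proof}

\begin{coro}\label{masscor}
\begin{itemize}
\item[(i)] Let $(M,g)$ be asymptotically Schwarzschild with $\Sc\geq0$ outside a compact set. There is $r_2$ such that every surface $\Sigma\subset M\setminus B_{r_2}$, of any area, satisfies $m_H(\Sigma)\leq m$.
\item[(ii)] In the Schwarzschild manifold, let $\sigma>m/2$. Every surface $\Sigma\subset\{r\geq\sigma\}$ of sufficiently large area satisfies $m_H(\Sigma)\leq m$, with equality only for centred spheres.
\end{itemize}
\end{coro}
\begin{proof}
(i) A maximizer from Theorem \ref{main1} encloses $B_{\delta R}$. By Lemma \ref{ekms}, its Euclidean principal curvatures are $(1+o(1))R^{-1}$. Its Euclidean outer parallel surface at distance $t$ lies in $\{r\geq\delta R+t\}$ and thus has $H=(2+o(1))(R+t)^{-1}>0$. These surfaces foliate the exterior, so the maximizer is outward minimizing. By \cite{HI}, $\mu(R)\leq m$ for all $R$ larger than some $R_3$. For surfaces with $R\leq R_3$ and $m_H\geq0$, Lemma \ref{round} shows that $m_H\to0$ as $r_{\min}\to\infty$.

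(ii) Let $\varrho_0>2m$ be the area radius of $\{r=\sigma\}$. Choose a smooth non-decreasing function $\mathfrak m$ with $\mathfrak m(\varrho)=0$ for $\varrho\leq2m$ and $\mathfrak m(\varrho)=m$ for $\varrho\geq\varrho_0$. The metric
$$(1-2\mathfrak m(\varrho)/\varrho)^{-1}d\varrho^2+\varrho^2g_{S^2}$$
on $\RR^3$ contains the Schwarzschild region $\{r\geq\sigma\}$ and has scalar curvature $4\mathfrak m'\varrho^{-2}\geq0$. Its centred spheres are strictly mean convex, so there is no closed minimal surface. The large centred spheres are the spheres $\Sigma(R)$ and have Hawking mass $m$. Now apply Theorem \ref{main2}.
\end{proof}

We turn to the area preserving Willmore flow. Its normal speed is the left hand side of (\ref{EL}), with $\lambda(t)$ chosen to keep the area constant, and it does not decrease the Hawking mass. We use Jachan's theorem \cite{J} in the form given in \cite[Theorem 2.2 and Appendix A]{K}, where $\Sc=O(r^{-5})$ is assumed. Suppose that the initial sphere is homologous to a coordinate sphere and has $m_H\geq0$, and that the flow avoids a sufficiently large ball depending only on $(M,g)$. Then the flow exists for all times, $A$ and its derivatives stay bounded, and a subsequence converges smoothly to a surface of Willmore type.

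\begin{coro}\label{flow}
Let $(M,g)$ be asymptotically Schwarzschild with $\Sc=O(r^{-5})$. There are $r_0,R_0,\epsilon>0$ with the following property. If $\Sigma\subset M\setminus B_{r_0}$ is a sphere with $R\geq R_0$ and $m_H(\Sigma)>m-\epsilon$, then the area preserving Willmore flow starting at $\Sigma$ exists for all times and converges smoothly to $\Sigma(R)$.
\end{coro}
\begin{proof}
Take $r_0=s$ large and $\epsilon=\gamma/s$. As long as $\Sigma_t$ lies in $\{r\geq s\}$, it is embedded by Lemma \ref{param} and encloses $\overline B_{2s}$ by Proposition \ref{barrier}. By continuity, this holds throughout the flow, so Jachan's theorem applies. By Theorem \ref{main3}, the subsequential limit it provides is $\Sigma(R)$. Hence $m_H(\Sigma_t)\to m_H(\Sigma(R))$. Every sequence of times tending to infinity has a smoothly convergent subsequence, and by Theorem \ref{main1} its limit is $\Sigma(R)$.
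\end{proof}

This complements the flow result of \cite{K}, which needs nearly centred initial data but allows them to have negative Hawking mass.

\begin{rema}
The set $U$ in Theorem \ref{main2} cannot be omitted. In the Schwarzschild manifold, consider the union of a centred sphere of area radius $R$ and a centred sphere approaching the horizon. Its Hawking mass tends to $m(1+4m^2R^{-2})^{1/2}>m$. Connected examples are described in the remark following \cite[Corollary 5.4]{K}. We have removed the assumption that the competitors enclose $\partial M$ only in the Schwarzschild case, see Corollary \ref{masscor} (ii).
\end{rema}

\appendix
\section{Sharpness of the conditions on the scalar curvature}

Let $m=2$. We use the Lyapunov--Schmidt reduction of \cite{EK1}. For $|\xi|<1$ and large $R$, it yields a perturbation $\Sigma_{\xi,R}$ of $\partial B_R(R\xi)$ of area $4\pi R^2$. This surface is of Willmore type if and only if $\xi$ is a critical point of
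$$
G_R(\xi)=R^2\bigg(\int_{\Sigma_{\xi,R}}H^2d\mu-16\pi+64\pi R^{-1}\bigg).
$$
Locally uniformly in $\xi$ as $R\to\infty$,
\begin{gather*}
G_R(\xi)=F(|\xi|)+2R\int_{\RR^3\setminus B_R(R\xi)}\Sc\,dx+o(1),\\
F(t)=64\pi+\frac{32\pi}{1-t^2}-\frac{48\pi}t\log\frac{1+t}{1-t}-128\pi\log(1-t^2).
\end{gather*}
The two examples below are variants of those in \cite{EK1,EK2}. Let $\kappa(r)$ be a smooth function such that $r^j\kappa^{(j)}$ is bounded for each $j\geq0$. The metric
$$
\bigg(1+\frac1r+\frac18\int_r^\infty t^{-2}\int_t^\infty\kappa(\tau)\tau^{-2}d\tau\,dt\bigg)^4g_e
$$
is rotationally symmetric and asymptotically Schwarzschild, with $\Sc=-(1+o(1))\kappa r^{-4}$.

\medskip\noindent\textbf{The constant in (\ref{sharp}).} For $t=|\xi|$, we have
$$
I(t):=\int_{\RR^3\setminus B_1(\xi)}r^{-4}dx=\frac{2\pi}{1-t^2}+\frac\pi t\log\frac{1+t}{1-t}.
$$
Put $F_k=F-2kI$. As $t\to1$, we have $F_8\to\infty$, while $F_k\to-\infty$ for $k>8$. Given $t_0\in(0,1)$ and any $k>8$ sufficiently close to $8$, there are thus $t_0<t_1<t_2<1$ with $F_k(t_1)>\max\{F_k(t_0),F_k(t_2)\}$.

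Given $\beta>0$, choose $\kappa$ with values in $[8,8+\beta]$ as follows. For each integer $j\geq1$ and each $n$, it equals $8+\beta/j$ on intervals $[R/n,nR]$ with $R$ arbitrarily large. Along suitable such radii, $G_R$ converges to $F_{8+\beta/j}(|\xi|)$. For large $j$, it therefore has a local maximum with $t_0<|\xi|<t_2$. Letting $t_0\to1$, we obtain a slowly divergent sequence of spheres of Willmore type whose Hawking masses tend to $m$. Here $\liminf r^4\Sc\geq-2m^2-\beta$. So $2m^2$ cannot be replaced by a larger constant in Theorem \ref{main3}.

\medskip\noindent\textbf{Non-uniqueness of maximizers.} Let $\chi\geq0$ be a non-zero smooth function supported in $(1,3/2)$. Put $R_j=j!$ and $\kappa(r)=-n\sum_j\chi(r/R_j)$. Then $\Sc\geq0$ in the end. For $|\xi|=1/2$,
$$
\lim_{j\to\infty}\big(G_{R_j}(\xi)-G_{R_j}(0)\big)=F(1/2)-2n\int_{B_1(\xi)}\chi(r)r^{-4}dx,
$$
which is negative for large $n$. Hence, for large $j$, the centred sphere $\Sigma_{0,R_j}$ is not a maximizer. The maximizers of Theorem \ref{main1} are connected, so none of those of area $4\pi R_j^2$ is invariant under all rotations. There are therefore infinitely many of them.

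\end{document}
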